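\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\NN}{\mathbb N}\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathbb L}\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\cj}[1]{\langle #1\rangle}
\newcommand{\Proof}{\noindent{\bf Proof. }}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]

\begin{document}
\begin{center}
{\LARGE On the arithmetic properties of values of\\[4pt] Hecke-Mahler series of higher rank.}
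\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\footnotesize{\bf Abstract.}
We extend Mahler's method to sums of a rational function over a semigroup with several independent generators. The generators may be any number of Pisot numbers generating one and the same field, or any two integers greater than $1$. At every regular algebraic point, the algebraic relations between values of such series are generated by linear relations, and these come from the functions. The result applies to Hecke-Mahler series of totally real fields of every degree. It also shows that $\sum_{a,b}z^{2^a3^b}$ and all its derivatives take algebraically independent values at each non-zero algebraic point of the unit disc.}

{\footnotesize\tableofcontents}

\section{Introduction, results.}

Let $w>0$ be a quadratic irrational. The Hecke-Mahler series
\[f_w(u_1,u_2)=\sum_{l\geq1}\ \sum_{1\leq h\leq lw}u_1^lu_2^h\]
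is one of the first functions to which Mahler \cite{Ma} applied his method. After work of Loxton and van der Poorten \cite{LP} and of Masser \cite{M2}, Pellarin \cite{Pe} found all the algebraic relations between its values at algebraic points. These results rest on one fact. Up to a monomial change of variables and a rational function, $f_w$ has the form $\sum_{n\geq0}R(\eta^n.u)$, where $R$ is rational and $\eta$ is a unit of $\QQ(w)$ acting on the torus $\mathbb G_m^2$. At the end of his paper (Problem (2)), Pellarin leaves open the following question.

\medskip
\noindent{\bf Problem.} {\em Carry this theory over to totally real fields of degree $d>2$.}
\medskip

Such a field has $r=d-1$ independent units, and the sum above becomes
\begin{equation}\label{multi}
\sum_{n_1,\ldots,n_r\geq0}R(\eta_1^{n_1}\cdots\eta_r^{n_r}.u).
\end{equation}
Series of this shape already exist in one variable. The simplest is
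\[F(z)=\sum_{a,b\geq0}z^{2^a3^b},\qquad F(z)-F(z^2)-F(z^3)+F(z^6)=z.\]

For $r\geq2$, about $(\log N)^{r-1}$ elements of the semigroup lie between $N$ and $2N$. The tails of the series therefore involve an unbounded number of terms of comparable order, and the known methods stop here. The general theory of Adamczewski and Faverjon \cite{AF}, refined by Brechler \cite{Br}, treats several transformations at once, but each function must satisfy a finite system for a single one. The theorems of \cite{BL,LOW} remove the hypothesis that $w$ is quadratic, but keep a single slope. Corvaja and Zannier \cite{CZ} deduce from the Subspace Theorem that $\sum\alpha^{n_k}$ is transcendental when $\liminf n_{k+1}/n_k>1$, whereas for $F$ this ratio tends to $1$. Pellarin suggests that their techniques give transcendence results in his problem, but supplies no proof. Finally, counting digits gives the transcendence of $F(\alpha)$ when $1/\alpha$ is a Pisot or Salem number; see \cite{BBCP} and the account of the work of Erd\H os, Straus and Kaneko in \cite{KOT}. To our knowledge, even the irrationality of $F(2/3)$ has not been established in print.

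We determine all the algebraic relations between values of series such as (\ref{multi}) at an arbitrary regular algebraic point (theorem \ref{T1}). This answers the problem in every degree, for the series (\ref{multi}) built on Pisot units and for points which differ from a common point by isogenies and torsion (corollary \ref{C1}). We do not treat several multiplicatively independent points together, as \cite{Pe} does for $d=2$. This and the other limits of the method are listed in section \ref{other}.

As in every form of Mahler's method, the delicate step is to show that an auxiliary function has a non-zero value. Neither Masser's vanishing theorem \cite{M1} nor the Subspace Theorem is used. We instead prescribe the exponents of the auxiliary polynomial. They form a set whose elements are far apart, and which is nevertheless almost invariant under translation by the exponents of the tail. Almost invariance lets Siegel's lemma work. The spacing forces the first non-zero term of the auxiliary function to dominate all the others. For Pisot numbers the set consists of the lattice points in a thin tube. For two coprime integers we obtain it by mapping $\ZZ$ to a euclidean space of large dimension and cutting with a random ball.

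\subsection{Tori, semigroups and functional equations.}

Let $K\subset\RR$ be a number field of degree $d\geq1$. We denote by $\nu=\nu^{(1)},\ldots,\nu^{(d)}$ the conjugates of $\nu\in K$, and we put
\[\cj\nu=\max_{2\leq i\leq d}|\nu^{(i)}|\qquad(\cj\nu=0\mbox{ if }d=1).\]
Let $M\subset K$ be a free $\ZZ$-module of rank $d$, with $M=\ZZ$ if $d=1$, and let $S=\{\beta\in K:\beta M\subset M\}$. We work in the torus $\TT=\mathrm{Hom}(M,\CC^\times)\cong(\CC^\times)^d$. The value of $u\in\TT$ at $\nu\in M$ is written $u^\nu$. The order $S$ acts by $(\beta.u)^\nu=u^{\beta\nu}$. There is a unique real number $\lambda(u)$ such that
\begin{equation}\label{lam}
\log|u^\nu|=-\lambda(u)\nu+O(\cj\nu)\qquad(\nu\in M),
\end{equation}
as one sees by writing the left side as a linear form in the conjugates of $\nu$. We set $\cD=\{u\in\TT:\lambda(u)>0\}$. For $d=1$ this is the punctured unit disc.

Let $\cH$ be the field of formal series $\sum_{\nu\in K}c_\nu U^\nu$ with complex coefficients whose set of exponents is well ordered in $\RR$. The least exponent is denoted by $\ord$. The field $\cH$ contains the field $\Qb(U)$ of rational functions on $\TT$. For $\gamma\in K$ with $\gamma>0$, let $\sigma_\gamma$ be the automorphism $U^\nu\mapsto U^{\gamma\nu}$ of $\cH$.

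\begin{Definition}{\em
Let $\eta_1,\ldots,\eta_r\in S$ be greater than $1$. The semigroup $\Gamma=\{\eta_1^{n_1}\cdots\eta_r^{n_r}:n_j\geq0\}$ is {\em admissible} in each of the following cases.
\begin{itemize}
\item[(a)] $d\geq2$ and $\cj{\eta_j}<1$ for all $j$.
\item[(b)] $d=1$ and the $\eta_j$ have a common prime factor.
\item[(c)] $d=1$, $r=2$, and $\eta_1,\eta_2$ are coprime.
\end{itemize}}
\end{Definition}

Thus any two integers greater than $1$ generate an admissible semigroup. {\em Throughout, $\Gamma$ is admissible.} By an {\em operator} we mean a finite sum
\[L=1+\sum_{\gamma\in\Gamma,\ \gamma>1}c_\gamma\sigma_\gamma,\qquad c_\gamma\in\Qb.\]
It is {\em split} if it is a product of operators of the form $1-a\sigma_\gamma$. If $R\in\Qb(U)$ has positive order, the equation $Lf=R$ has exactly one solution of positive order, namely $\sum_{k\geq0}(1-L)^kR$. We call it {\em the} solution. It has the form
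\begin{equation}\label{series}
f=\sum_{\gamma\in\Gamma}a_\gamma\,\sigma_\gamma R.
\end{equation}
The series (\ref{multi}) corresponds to the split operator $\prod_j(1-\sigma_{\eta_j})$.

The {\em size} of a finite family of algebraic numbers is the logarithm of the maximum of their least common denominator and of the absolute values of their conjugates. The size of a polynomial is that of its coefficients. A family $(a_\gamma)_{\gamma\in\Gamma}$ in a number field is {\em moderate} if $(a_\gamma)_{\gamma\leq x}$ has size $O(\log x)$. The family in (\ref{series}) is moderate, since only the terms with $k=O(\log x)$ contribute to it up to $x$.

A point $u\in\cD$ is {\em regular} for $R$ if $R$ is defined at $\gamma.u$ for all $\gamma\in\Gamma$. For any moderate family we then put $f(u)=\sum a_\gamma R(\gamma.u)$. Convergence is checked in section \ref{half}.

\subsection{The main theorems.}

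\begin{Theorem}\label{T1}
For $i=1,\ldots,m$, let $f_i$ be the solution of $L_if_i=R_i$, where $L_i$ is a split operator and $R_i\in\Qb(U)$ has positive order. Let $u\in\cD$ be an algebraic point, regular for all the $R_i$. Then $f_1(u),\ldots,f_m(u)$ are algebraically independent if and only if $f_1,\ldots,f_m$ are $\Qb$-linearly independent modulo $\Qb(U)$.

In general, the ideal of algebraic relations over $\Qb$ between these numbers is generated by the relations $\sum c_if_i(u)=\rho(u)$, where $c_i\in\Qb$ and $\sum c_if_i=\rho\in\Qb(U)$.
\end{Theorem}

For a single value, the operator can be arbitrary, and in some cases no functional equation is needed.

\begin{Theorem}\label{T2}
Let $u\in\cD$ be an algebraic point.
\begin{itemize}
\item[(i)] Let $f$ be the solution of $Lf=R$, where $L$ is any operator and $R\in\Qb(U)$ has positive order. If $f\notin\Qb(U)$ and $u$ is regular for $R$, then $f(u)$ is transcendental.
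\item[(ii)] Let $\mu\in M$ be positive, and let $(a_\gamma)$ be a moderate family with infinitely many non-zero terms. Then $\sum_{\gamma\in\Gamma}a_\gamma u^{\gamma\mu}$ is transcendental.
\end{itemize}
\end{Theorem}

For example, the solution of $f(z)=z+f(z^2)+f(z^3)$ is transcendental at every algebraic $\alpha$ with $0<|\alpha|<1$. So is $\sum_{n\in A}z^n$, for every infinite set $A$ of integers of the form $2^a3^b$.

\subsection{Totally real fields, and two independent bases.}

Let $K$ be totally real, with $d\geq2$. By Dirichlet's theorem, $S$ contains multiplicatively independent, totally positive units $\eta_1,\ldots,\eta_{d-1}$ with $\cj{\eta_j}<1$. We fix any such units, and let $\Gamma$ be the semigroup they generate. Let $\cO$ be the set of positive $\nu\in K$ whose other conjugates have prescribed signs. By Shintani's theorem \cite{Sh}, the group generated by the $\eta_j$ has a fundamental domain $\Delta$ in $\cO$ which is a finite disjoint union of relatively open simplicial cones spanned by elements of $M\cap\cO$. Hence $R_\Delta=\sum_{\nu\in M\cap\Delta}U^\nu$ is a rational function of positive order. We define the {\em Hecke-Mahler series}
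\[f_\Delta=\sum_{\nu\in M\cap\Gamma\Delta}U^\nu=\sum_{\gamma\in\Gamma}\sigma_\gamma R_\Delta.\]
For $d=2$ and $\Delta=\{\nu>0:1<-\nu/\nu^{(2)}\leq\eta_1^2\}$, this is the series $f$ of \cite{Pe}, where our $M$ is denoted $M^*$.

\begin{Corollary}\label{C1}
Let $v\in\cD$ be algebraic. For $i=1,\ldots,m$, let $u_i=\zeta_i\,(\beta_i.v)$, where $\zeta_i$ is a torsion point and $\beta_i\in S$ is positive. Suppose that the $u_i$ are regular for $R_\Delta$.
\begin{enumerate}
\item The algebraic relations between the numbers $f_\Delta(u_i)$ are generated by linear ones. For algebraic $c_i$, the number $\sum c_if_\Delta(u_i)$ is algebraic if and only if the function $\sum c_if_\Delta(\zeta_i(\beta_i.U))$ is rational.
\item If the $\beta_i$ are totally positive and the formal sums $\sum_{\nu\in M\setminus\{0\}}\zeta_i^\nu U^{\beta_i\nu}$ are $\CC$-linearly independent, then the numbers $f_\Delta(u_i)$ are algebraically independent.
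\end{enumerate}
In particular, $f_\Delta$ takes a transcendental value at every regular algebraic point of $\cD$.
\end{Corollary}

The linear independence in the second part is the analogue in degree $d$ of the ``semi-freeness'' of \cite{Pe}.

\begin{Corollary}\label{C2}
Let $p,q\geq2$ be coprime, let $F(z)=\sum_{a,b\geq0}z^{p^aq^b}$, and let $\alpha$ be algebraic with $0<|\alpha|<1$. Then the numbers
\[F^{(l)}(\alpha^n)\qquad(l\geq0,\ n\geq1,\ pq\nmid n)\]
are algebraically independent.
\end{Corollary}

The functional equation expresses the values with $pq\mid n$ in terms of these, so the corollary accounts for all the relations.

\section{Algebraic tools.}

\subsection{Convergence, and proof of one half of theorem \ref{T1}.}\label{half}

A rational function of positive order can be written $R=A/(1-A')$, where $A,A'$ are finite sums with positive exponents. Hence the exponents of $R=\sum r_\mu U^\mu$ lie in a finitely generated additive semigroup of positive elements of $M$. They satisfy $\mu\gg1$ and $\cj\mu\ll\mu$. For $x\geq1$, those with $\mu\leq x$ are $O(x^d)$ in number, and their coefficients form a family of size $O(x)$.

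Since $\cj\gamma\leq1$ on $\Gamma$, (\ref{lam}) gives $\log|u^{\gamma\mu}|=-\lambda(u)\gamma\mu+O(\mu)$. Also, $\Gamma$ has $O((\log x)^r)$ elements up to $x$. Therefore, if $(a_\gamma)$ is moderate,
\begin{equation}\label{major}
\sum_{\gamma>N}\sum_\mu|a_\gamma r_\mu u^{\gamma\mu}|\,e^{\lambda(u)\gamma\mu/2}\leq1
\end{equation}
for large $N$, locally uniformly in $u\in\cD$. So $\sum a_\gamma R(\gamma.u)$ is a meromorphic function on the connected set $\cD$, holomorphic at the regular points.

Suppose now that $\sum c_if_i=\rho\in\Qb(U)$ in $\cH$, with the notation of theorem \ref{T1}. Near a point $\gamma.u$ with $\gamma$ large, all the formal series involved converge absolutely to the corresponding functions. The identity therefore holds between meromorphic functions on $\cD$. In particular $\rho$ is defined at $u$, and $\sum c_if_i(u)=\rho(u)$ is algebraic. This proves the ``only if'' part of theorem \ref{T1}.

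\subsection{Fields with dilations.}

A {\em field with dilations} is a field $\cF$ with the following data.
\begin{itemize}
\item A valuation $\ord$ with values in an ordered real vector space.
\item A subfield of {\em constants} $\cC\supset\CC$, contained in the valuation ring and mapping isomorphically onto the residue field.
\item An action of $\Gamma$ by $\cC$-automorphisms $\sigma_\gamma$, with $\ord\sigma_\gamma x=\gamma\ord x$.
\end{itemize}
The field $\cH$ is an example, with $\cC=\CC$.

\begin{Lemma}\label{kernel}
Let $W$ be a $\cC$-vector space on which $\Gamma$ acts by automorphisms, and let $L$ be an operator. If $x\in\cF\otimes_\cC W$ satisfies $Lx=0$, then $x\in W$. In particular, the kernel of $L$ on $\cF$ is contained in $\cC$.
\end{Lemma}
\Proof Let $\ord x$ be the least order of a coordinate of $x$ in a basis of $W$. It does not depend on the basis, so $\ord\sigma_\gamma x=\gamma\ord x$. If $\ord x<0$, the term of $Lx$ with the largest $\gamma$ has smaller order than all the others, which is impossible. Hence $x=x_0+x_+$ with $x_0\in W$ and $\ord x_+>0$. Now $Lx_0\in W$ and $\ord Lx_+=\ord x_+>0$. Thus $Lx_+=0$ and $x_+=0$.

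\begin{Lemma}\label{disjoint}
Let $V$ be an $\cF$-vector space on which $\Gamma$ acts by bijective semilinear maps $\sigma_\gamma$, and let $L$ be a split operator. Elements of $\ker L\subset V$ which are linearly independent over $\cC$ are linearly independent over $\cF$.
\end{Lemma}
\Proof We use induction on the number of factors, the case $L=1$ being empty. Write $L=(1-a\sigma_\gamma)L'$, $W'=\ker L'$ and $V'=\cF W'$. By induction $V'\cong\cF\otimes_\cC W'$, so lemma \ref{kernel} gives $\ker L\cap V'=W'$. Thus $\ker L/W'$ embeds in $V/V'$. Its elements satisfy $a\sigma_\gamma x=x$, because $(1-a\sigma_\gamma)\ker L\subset W'$.

It suffices to show that $\cC$-independent elements $x_i$ of $\ker L/W'$ are $\cF$-independent in $V/V'$. If not, take a shortest relation $x_1+\sum_{i\geq2}\phi_ix_i=0$. Applying $a\sigma_\gamma$ and subtracting, we get $\sigma_\gamma\phi_i=\phi_i$. Then $\phi_i\in\cC$ by lemma \ref{kernel}, a contradiction.

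\subsection{A multiplicity estimate.}

\begin{Definition}{\em
A tuple $(f_1,\ldots,f_m)$ in $\cH$ has {\em property Z} if for every $D$ there is an integer $c\geq1$ such that
\[\ord P(U,f_1,\ldots,f_m)\leq T(\log T)^c\]
for all $T\geq3$ and all non-zero finite sums $P=\sum p_{\nu,I}U^\nu Y_1^{i_1}\cdots Y_m^{i_m}$ with $p_{\nu,I}\in\CC$, $\nu\in M$, $|\nu|\leq T$ and $|I|=i_1+\cdots+i_m\leq D$.}
\end{Definition}

Baker's theorem \cite[Theorem 3.1]{Ba} bounds a non-zero number $|\eta_1^{b_1}\cdots\eta_r^{b_r}-1|$, with $b_j\in\ZZ$, from below by a fixed negative power of $\max(2,|b_1|,\ldots,|b_r|)$. So there is $c_0$ with
\begin{equation}\label{baker}
\gamma-\gamma'\geq\gamma\,(\log3\gamma)^{-c_0}\qquad(\gamma,\gamma'\in\Gamma,\ \gamma>\gamma').
\end{equation}
We need this only for theorem \ref{T2}(ii).

\begin{Proposition}\label{PZ}
Property Z holds for:
\begin{enumerate}
\item the series $f_1,\ldots,f_m$ of theorem \ref{T1}, if they are $\Qb$-linearly independent modulo $\Qb(U)$;
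\item the series $f$ of theorem \ref{T2}(i);
\item the series $f=\sum a_\gamma U^{\gamma\mu}$ of theorem \ref{T2}(ii), if the ratios of consecutive elements of $\{\gamma:a_\gamma\neq0\}$ are bounded.
\end{enumerate}
\end{Proposition}

We first pass to a limit in which approximate relations become exact. The first case then follows the pattern of Kubota's independence theorem \cite{Ku}, with differentials used in the manner of Ax \cite{Ax}.

\medskip

\Proof Suppose that property Z fails for some $D$. For each $k\geq1$ we then have $T_k\geq3$ and a polynomial $P_k$ as in the definition, with $\ord P_k(U,f_1,\ldots,f_m)>T_k(\log T_k)^k$.

Fix a non-principal ultrafilter on the indices $k$. Let ${}^*\RR,{}^*\CC,{}^*\cH$ be the ultrapowers, and let $T=(T_k)\in{}^*\RR$. Call $x\in{}^*\RR$ {\em limited} if $|x|\leq T(\log T)^c$ for some $c\in\NN$. As $\log T\geq\log3>1$, the limited numbers form a convex real vector subspace containing $\RR$. The elements of ${}^*\cH$ whose order is limited or positive form a valuation ring. Its maximal ideal consists of $0$ and the elements of positive unlimited order. Its residue field $\cF$, with the valuation induced by $\ord$, is a field with dilations, with constants $\cC={}^*\CC$.

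Consider the classes in ${}^*\cH$ of sequences of finite sums, with exponents in $K$, for which the largest absolute value of an exponent is limited. They form a ring. Let $\cK$ be its field of fractions. Non-zero elements of $\cK$ have limited order, so $\cK$ embeds in $\cF$. It contains $\cC$ and $\Qb(U)$, and $\sigma_\gamma\cK=\cK$. The sequence $(P_k)$ shows that {\em the images of $f_1,\ldots,f_m$ in $\cF$ are algebraically dependent over $\cK$.}

\medskip

\noindent{\bf (1) and (2).} In case (1), put $L=L_1\cdots L_m$. The differentials $\mathrm df_i\in\Omega_{\cF/\cK}$ are $\cF$-linearly dependent, since the characteristic is zero. They are killed by $L$, because $Lf_i\in\cK$. By lemma \ref{disjoint} there are $c_i\in\cC$, not all zero, such that $g=\sum c_if_i$ satisfies $\mathrm dg=0$. Hence $g$ is algebraic over $\cK$. In case (2) we have the same conclusion at once, with $g=f$.

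The trace divided by the degree is a $\cK$-linear projection from the algebraic closure of $\cK$ in $\cF$ onto $\cK$. It commutes with the $\sigma_\gamma$. So the image $\rho\in\cK$ of $g$ satisfies $L\rho=\sum c_iLf_i$. Both sides belong to $\cK$, and the equality therefore holds in ${}^*\cH$.

Taking a suitable index $k$, we get complex numbers $c_i$, not all zero, and a quotient $\rho$ of finite sums, with $L(\rho-\sum c_if_i)=0$ in $\cH$. By lemma \ref{kernel}, the difference is constant. Thus $A'\sum c_if_i=A$ for finite sums $A,A'$, and we may assume that $A'$ has a non-zero constant term. Deleting the terms whose exponents are outside $M$ preserves this equality. Finally, consider the $\Qb$-algebra generated by the $c_i$, the coefficients of $A,A'$, and the inverses of those which are non-zero. It has a homomorphism to $\Qb$. Applying it, we obtain a non-trivial $\Qb$-linear combination of the $f_i$ in $\Qb(U)$, contrary to the hypothesis.

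\medskip

\noindent{\bf (3).} The derivation $\theta:U^\nu\mapsto\nu U^\nu$ does not decrease orders. It acts on $\cF$ and preserves $\cK$, hence also the finite extension $\cK(f)$. So $\sum_{j=0}^nA_j\theta^jf=0$ in $\cF$, for some $A_j\in\cK$ not all zero. After clearing denominators and multiplying by a monomial, the $A_j$ are classes of finite sums with exponents in $[0,T']$, where $T'\geq T$ is limited, and their constant terms $e_j$ are not all zero.

Let $\gamma$ be a limited element of the ultrapower of $\{\gamma:a_\gamma\neq0\}$, with $\gamma\geq T'(\log T)^{c'}$. If $c'\in\NN$ is large, (\ref{baker}) shows that $f$ has no exponent in $[\gamma\mu-T',\gamma\mu)$. The coefficient of $U^{\gamma\mu}$ in $\sum A_j\theta^jf$ is then $a_\gamma\sum_je_j(\gamma\mu)^j$. It must vanish, because $\gamma\mu$ is limited. Since the ratios are bounded, there are infinitely many such $\gamma$. A non-zero polynomial of degree at most $n$ cannot have so many roots, and the proposition is proved.

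\section{Arithmetic and analytic tools.}

\subsection{Separated sets of exponents.}

For $\kappa>0$ and large $x$, put
\[\omega_\kappa(x)=\exp\exp\big((\log\log x)^\kappa\big).\]
We have $\omega_\kappa\circ\omega_{\kappa'}=\omega_{\kappa\kappa'}$ and $\omega_1(x)=x$. Every power of $\log x$ is $o(\omega_\kappa(x))$. If $\kappa<\kappa'$, every power of $\omega_\kappa(x)$ is $o(\omega_{\kappa'}(x))$.

The next proposition plays the part usually given to a vanishing theorem.

\begin{Proposition}\label{PB}
Let $R_1,\ldots,R_m\in\Qb(U)$ have positive order, and let $c,D,E$ be positive integers. For every large $N_0$ there is $N\in[N_0,N_0^3]$ with the following property. Put
\[X=N(\log N)^c,\qquad G=\omega_{1/4}(N).\]
Let $\cA$ be the set of sums of at most $D$ numbers $\gamma\mu\leq X$, where $\gamma\in\Gamma$, $\gamma>N$, and $\mu$ is an exponent of some $R_i$; in particular $0\in\cA$. Then for every $T\geq N\log N$ there is a non-empty finite set $B\subset M\cap[0,T]$ such that:
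\begin{enumerate}
\item $\cj\nu\leq1$ for all $\nu\in B+\cA$;
\item distinct elements of $B+\cA$ differ by at least $G$;
\item $B+\cA$ has at most $36^dE\,\#B$ elements in $[0,ET]$.
\end{enumerate}
\end{Proposition}

What matters in the third condition is that the constant does not depend on $D$.

\medskip

\noindent{\bf Proof in the cases (a) and (b).} We take $N=N_0$.

In case (a), choose $c'>0$ with $\cj{\eta_j}\leq\eta_j^{-2c'}$ for all $j$. Then $\cj\gamma\leq\gamma^{-2c'}$ on $\Gamma$. The numbers $\mu$ which occur satisfy $\cj\mu\ll\mu\leq(\log N)^c$. Hence $\cj\nu\leq\varepsilon:=N^{-c'}$ on $\cA$. Put
\[B=\{\nu\in M:0\leq\nu\leq T,\ \cj\nu\leq\varepsilon\}.\]
On $B+\cA$ we have $\cj\nu\leq2\varepsilon$, which gives (1). The norms of the non-zero elements of $M$ are bounded away from $0$. So distinct elements of $B+\cA$ differ by $\gg\varepsilon^{1-d}$, which gives (2). Cut $[0,ET]$ into $E$ intervals of length $T$, and cut the complex disc of radius $2\varepsilon$ into at most $36$ pieces of diameter at most $\varepsilon$. This divides $(B+\cA)\cap[0,ET]$ into at most $36^{d-1}E$ classes. Subtracting its least element maps each class into $B$, which gives (3).

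In case (b), let $\pi$ be a common prime factor of the $\eta_j$, and let $k=\lceil\log N/\log\max\eta_j\rceil$. Then $\pi^k$ divides every $\gamma>N$, and $\pi^k\geq G$. We take $B=\pi^k\ZZ\cap[0,T]$.

\medskip

In case (c) the elements of $\cA$ have no large common divisor. The rest of this section deals with that case.

\subsection{Random balls.}

The following lemma adapts two known devices: the Gaussian construction of almost invariant sets \cite{CW}, and the cutting of a euclidean space by random balls \cite{CC}.

\begin{Lemma}\label{balls}
Let $\cA\subset\NN$ be a finite set containing $0$, let $G,T\geq1$, and let $E\geq1$ be an integer. Let $x:\ZZ\to\RR^k$ satisfy
\[|x(n+h)-x(n)|\leq\varepsilon,\qquad|x(n+h+g)-x(n)|\geq\varrho\]
for all $n\in\ZZ$, all $h\in\cA$ and all integers $1\leq g\leq G$. Suppose that $0<\varepsilon\leq1/4$, $\varrho\geq4$ and
\begin{equation}\label{prob}
\#\cA\,\big(e^{-1/(800\varepsilon^2)}+Ge^{-\varrho^2/32}\big)\leq1/4.
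\end{equation}
Then there is a non-empty set $B\subset\ZZ\cap[0,T]$ such that distinct elements of $B+\cA$ differ by more than $G$, and $B+\cA$ has at most $3E\,\#B$ elements in $[0,ET]$.
\end{Lemma}
\Proof Let $\psi$ be the standard Gaussian density on $\RR^k$. For $(z,t)\in\RR^k\times\RR_{>0}$, put
\[V=\{n\in\ZZ:\psi(z-x(n))>t\}.\]
Let $B$ be the set of integers $n\in[0,T]$ such that $n+h\in V$ and $n+h+g\notin V$ for all $h\in\cA$ and $1\leq g\leq G$. Then $B+\cA$ is contained in $V$ and has the required spacing.

Fix an integer $n\in[0,T]$. The set of $(z,t)$ with $n\in V$ has Lebesgue measure $1$, and we regard it as a probability space. On it, $Z=z-x(n)$ is a standard Gaussian vector, and $\tau=\log(\psi(Z)/t)$ is an exponential variable of mean $1$. For an integer $n'$, with $y=x(n')-x(n)$, we have
\begin{equation}\label{inV}
n'\in V\iff\tau>|y|^2/2-Z\cdot y.
\end{equation}
The event $1/10<\tau<4$ has probability greater than $3/4$. If $|y|\leq\varepsilon$, then $-Z\cdot y\leq1/20$ outside a set of probability at most $e^{-1/(800\varepsilon^2)}$, and then $|y|^2/2-Z\cdot y<1/10$. If $|y|\geq\varrho$, then $Z\cdot y\leq|y|^2/4$ outside a set of probability at most $e^{-\varrho^2/32}$, and then $|y|^2/2-Z\cdot y\geq4$. By (\ref{prob}) and (\ref{inV}), $n\in B$ with probability at least $1/2$.

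We now integrate over all $(z,t)$. The integral of $\#B$ is at least $(\lfloor T\rfloor+1)/2$. That of $\#(V\cap[0,ET])$ is $\lfloor ET\rfloor+1\leq E(\lfloor T\rfloor+1)$. So for some $(z,t)$ we have $\#(V\cap[0,ET])<3E\,\#B$, and this $B$ is not empty.

\subsection{Characters attached to two coprime integers.}

Let $p,q\geq2$ be coprime. We look for many characters of $\ZZ$ such that each number $p^aq^b$ of a given magnitude is seen by very few of them, while each small positive integer is seen by many.

For $n,a,b\in\ZZ$, put
\[Z_n(a,b)=\{x\in q^b\ZZ[1/p]:n-x\in p^a\ZZ[1/q]\}.\]
The groups $\ZZ[1/p]$ and $\ZZ[1/q]$ have sum $\ZZ[1/pq]$ and intersection $\ZZ$. Hence $Z_n(a,b)$ is a coset of $p^aq^b\ZZ$. It is additive in $n$, and it shrinks when $a$ or $b$ increases.

Fix a real number $H>1$, the {\em level}. For $j\in\ZZ$, let $(a_j,b_j)$ be the unique pair of integers such that
\[a_j-b_j=j,\qquad g_j:=p^{a_j}q^{b_j}\in[H,pqH).\]
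From $j$ to $j+1$, either $a_j$ increases by $1$ or $b_j$ decreases by $1$. Moreover
\begin{equation}\label{aj}
a_j=\frac{\log H+j\log q}{\log pq}+O(1).
\end{equation}
We define homomorphisms $\chi_j:\ZZ\to\RR/\ZZ$ by $\chi_j(n)=Z_n(a_j,b_j)/g_j$, and we write $\|\cdot\|$ for the distance to $0$ in $\RR/\ZZ$.

\begin{Definition}{\em
The index $j$ {\em detects} $n$ at level $H$ if $Z_n(a_j,b_j)$ does not meet the interval $(-H/2,H/2)$. In that case $\|\chi_j(n)\|\geq1/(2pq)$. A {\em run} of $n$ is a maximal interval of indices which do not detect $n$.}
\end{Definition}

If $j$ does not detect $n$, then $Z_n(a_j,b_j)$ has exactly one element in $(-H/2,H/2)$. We call it the {\em label} of $j$. The cosets at two consecutive indices are nested, so the label is constant along a run. For a given $x$, the indices with $x\in Z_n(a_j,b_j)$ form an interval, so distinct runs have distinct labels.

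Let $0<n<H/2$. The indices with $a_j\leq0$ have label $0$, and those with $b_j\leq0$ have label $n$. So $n$ has two distinct infinite runs. The indices which detect $n$ all belong to
\[J=\{j:a_j>0,\ b_j>0\},\qquad\#J=O(\log H).\]

\begin{Lemma}\label{detect}
Let $H_0$ be large, and put $w=\exp((\log\log H_0)^{1/3})$. There is a level $H\in[H_0^{1/2},H_0]$ at which every integer $n$ with $1\leq n\leq e^w$ is detected by more than $w$ indices.
\end{Lemma}
\Proof Suppose not, and put $\ell=\log H_0$. At level $H_0$, some positive $n\leq e^w$ is detected by at most $w$ indices. It has at most $w+1$ runs.

We first show that there are $\Lambda\in[\ell^{1/2},\ell]$ and two distinct runs of $n$, each with at least $\Lambda$ elements, at distance at most $\Lambda/w^2$ from each other. Put $I=\lceil2\log w\rceil$ and $\Lambda_i=\ell w^{-4i}$ for $0\leq i\leq I$. Then $\Lambda_i\geq\ell^{1/2}$, because $I\log w=O((\log\ell)^{2/3})$. Let $m_i$ be the number of runs with at least $\Lambda_i$ elements, so that $m_0\geq2$.

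Suppose that $\Lambda=\Lambda_i$ does not work, where $i<I$. Between two consecutive runs counted by $m_i$ there are more than $\Lambda_i/w^2-1$ indices. At most $w$ of these detect $n$, and the others form at most $w$ runs. One of these runs has at least $\Lambda_i/w^4$ elements. So $m_{i+1}-1\geq2(m_i-1)$. If this happened for all $i<I$, we would get $m_I-1\geq2^I>w$, which is impossible. This gives $\Lambda$ and the two runs.

Let $j<j'$ be the closest indices of the two runs. Their labels are distinct elements of $Z_n(a_j,b_{j'})$, so they differ by at least $p^{a_j}q^{b_{j'}}\geq H_0q^{-(j'-j)}$. Put $k=\lceil\Lambda/w^2\rceil$. One of the two runs then has a label $x$ with
\begin{equation}\label{big}
|x|\geq H_0q^{-k}/2.
\end{equation}

We now pass to the level $H_1=H_0(pq)^{-k}\geq H_0^{1/2}$, where the pairs of exponents are $(a_j-k,b_j-k)$. At this level too, some positive $n'\leq e^w$ is detected by at most $w$ indices. So the run labelled $x$ contains an interval $[j_1,j_2]$, with $j_2-j_1\geq\Lambda/(2w)$, which lies in a run of $n'$ at level $H_1$. Let $x'$ be the label of the latter run.

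Both $n'x$ and $nx'$ belong to $Z_{nn'}(a_{j_2}-k,\,b_{j_1}-k)$. Distinct elements of this coset differ by at least
\[H_0\,p^{a_{j_2}-a_{j_1}}(pq)^{-k}>e^wH_0,\]
because $a_{j_2}-a_{j_1}\gg\Lambda/w$ by (\ref{aj}), while $k+w=o(\Lambda/w)$. But $|n'x-nx'|<e^wH_0$. Hence $n'x=nx'$. Since $e^w\leq p^k$, we obtain
\[|x|<e^wH_1/2\leq H_0q^{-k}/2,\]
which contradicts (\ref{big}).

\subsection{Proof of proposition \ref{PB} in the case (c).}

Let $\eta_1=p$ and $\eta_2=q$. Apply lemma \ref{detect} with $H_0=N_0^3$, and define $N$ by $N(\log N)^{c+1}=H$. Then $N\in[N_0,N_0^3]$. Write $\ell=\log N$, so that $H=X\ell$. Both $\log G$ and $\log\ell$ are $w^{o(1)}$.

Let $h=p^aq^b\mu\leq X$, where $a,b\geq0$, $p^aq^b>N$ and $\mu$ is a positive integer. There are three kinds of indices $j$.
\begin{itemize}
\item If $a_j\leq a$, then $0\in Z_h(a_j,b_j)$ and $\chi_j(h)=0$.
\item If $b_j\leq b$, then $h\in Z_h(a_j,b_j)$ and $\|\chi_j(h)\|\leq X/H=1/\ell$.
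\item Otherwise $a_j-a$ and $b_j-b$ are positive, and $p^{a_j-a}q^{b_j-b}<pq\,\ell^{c+1}$. So $j-(a-b)=O(\log\ell)$, and there are $O(\log\ell)$ such indices.
\end{itemize}
It follows that $\sum_{j\in J}\|\chi_j(h)\|^2=O(\log\ell)$. On the other hand, lemma \ref{detect} gives $\sum_{j\in J}\|\chi_j(g)\|^2\gg w$ for $1\leq g\leq G$. Put
\[x(n)=(\log\ell)^{-2}\big(e^{2\pi\mathrm i\chi_j(n)}\big)_{j\in J}\in\CC^J.\]
By the triangle inequality, this map satisfies the two inequalities of lemma \ref{balls} with $\varepsilon=O((\log\ell)^{-3/2})$ and $\varrho=w^{1/3}$. Since $\#\cA\leq\ell^{O(1)}$, condition (\ref{prob}) holds for large $N_0$. Lemma \ref{balls} provides the set $B$, and proposition \ref{PB} is proved.

\section{End of proof of theorems \ref{T1} and \ref{T2}.}

\subsection{A criterion of algebraic independence.}

\begin{Proposition}\label{PC}
For $i=1,\ldots,m$, let $f_i=\sum_{\gamma\in\Gamma}a_{i,\gamma}\sigma_\gamma R_i$, where $(a_{i,\gamma})_\gamma$ is moderate and $R_i\in\Qb(U)$ has positive order. Suppose that $(f_1,\ldots,f_m)$ has property Z. If $u\in\cD$ is algebraic and regular for all the $R_i$, then the numbers $\xi_i=f_i(u)$ are algebraically independent.
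\end{Proposition}

Let $\LL$ be a number field containing the coordinates of $u$, the $a_{i,\gamma}$ and the coefficients of the $R_i$. Put $\lambda=\lambda(u)$, and let $\hgt$ be the absolute logarithmic height. We use three standard facts (see \cite[Chapters 3 and 4]{Wa}).
\begin{itemize}
\item Liouville's inequality: $\log|\alpha|\geq-[\LL:\QQ]\hgt(\alpha)$ for $\alpha\in\LL^\times$.
\item For a non-zero integer polynomial $P$, the height of $P(\alpha_1,\ldots,\alpha_k)$ is at most $\log\mathrm{length}(P)+\sum_j\deg_j(P)\hgt(\alpha_j)$.
\item Siegel's lemma: $n_1$ homogeneous linear equations in $n_2\geq2n_1$ unknowns, with integer coefficients bounded by $A\geq1$, have a non-zero integer solution bounded by $n_2A$.
\end{itemize}

The coefficients of our auxiliary function will be polynomials in the $\xi_i$, and we shall need lower bounds for them. We therefore prove a quantitative statement, for $1\leq n\leq m$ and $e\geq0$. It clearly implies the proposition.

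\medskip

\noindent$(\mathrm S_{n,e})$ {\em For every $\delta$ there is $\kappa\geq1$ such that, for all large $t$,
\[|Q(\xi_1,\ldots,\xi_n)|\geq\exp(-\omega_\kappa(t))\]
for every non-zero $Q\in\LL[Y_1,\ldots,Y_n]$ of size at most $t$, of total degree at most $\delta$, and of degree at most $e$ in $Y_n$.}

\medskip

The statement $(\mathrm S_{1,0})$ follows from Liouville's inequality. For $n>1$, $(\mathrm S_{n,0})$ follows from the statements $(\mathrm S_{n-1,e})$, $e\geq0$. It remains to deduce $(\mathrm S_{n,e})$ from $(\mathrm S_{n,e-1})$, where $e\geq1$.

Fix $\delta$, and let $Q$ be as above, of degree exactly $e$ in $Y_n$. Let $Q_0\in\LL[Y_1,\ldots,Y_{n-1}]$ be its leading coefficient. We write $Y$ and $\xi$ for the $n$-tuples. All asymptotic notation refers to $t\to\infty$ and is uniform in $Q$.

\subsection{Choice of the parameters.}

Choose a basis of $M$, and let $u_{(1)},\ldots,u_{(d)}$ be the corresponding coordinates of $u$. There is $c_M$ such that, for $T\geq1$, every $\nu\in M$ with $|\nu|\leq T$ and $\cj\nu\leq1$ has coordinates bounded by $c_MT$. Put $c_1=2c_M\sum_j\hgt(u_{(j)})$. We choose the following constants, in this order.
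\begin{enumerate}
\item An integer $E$ with $\lambda E>[\LL:\QQ]c_1$.
\item An integer $D$ with
\begin{equation}\label{count}
\binom{D+n}{n}\geq2\,[\LL:\QQ]\,36^dE\,e\,\big((\delta+1)D+1\big)^{n-1}.
\end{equation}
\item The integer $c$ given by property Z for this $D$.
\item The number $\kappa$ given by $(\mathrm S_{n,e-1})$ for the total degree $(\delta+1)D$.
\end{enumerate}
Apply proposition \ref{PB} with $N_0=\omega_{10\kappa}(t)$, and with $r+c+2$ in place of $c$. It gives a number $N$. We put
\[\ell=\log N,\qquad T=N\ell^{r+1},\qquad X=T\ell^{c+1},\qquad s=\omega_{1/(5\kappa)}(N),\]
and we take the corresponding $G$, $\cA$ and $B$. We have $t\leq\omega_{1/(10\kappa)}(N)$. Hence $t$ and all fixed powers of $\ell$ are $o(s)$, and
\begin{equation}\label{scales}
s\leq\omega_\kappa(s)=\omega_{1/5}(N)=o(G),\qquad G=o(N).
\end{equation}
Since $X\leq N_0^4\leq\omega_{11\kappa}(t)$, it is enough to show that, for large $t$, the assumption
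\begin{equation}\label{small}
|Q(\xi)|\leq e^{-X}
\end{equation}
leads to a contradiction.

\subsection{The auxiliary function.}

For $i\leq n$, write $f_i=\varphi_i+y_i$, where
\[\varphi_i=\sum_{\gamma\leq N}a_{i,\gamma}\sigma_\gamma R_i,\qquad y_i=\sum_{\gamma>N}a_{i,\gamma}\sigma_\gamma R_i.\]
The first sum has $O(\ell^r)$ terms, and $\hgt(a_{i,\gamma}R_i(\gamma.u))=O(\gamma)$. So $\varphi_i(u)\in\LL$ and
\begin{equation}\label{head}
\hgt(\varphi_i(u))=O(N\ell^r)=o(T).
\end{equation}
A term of $y_i$ with exponent $\gamma\mu\leq X$ has $\gamma\ll X$ and $\mu\leq\ell^{r+c+2}$. There are $\ell^{O(1)}$ such terms, and their coefficients form a family of size $\ell^{O(1)}$.

We look for a polynomial
\[P(U,Y)=\sum_{b\in B}\ \sum_{|I|\leq D}p_{b,I}\,U^bY^I,\qquad p_{b,I}\in\ZZ.\]
Expand
\[P(U,Y-y)=\sum_\nu P_\nu(Y)\,U^\nu.\]
Each $P_\nu\in\LL[Y]$ has degree at most $D$. All exponents are non-negative, so {\em if $\nu\leq X$ and $P_\nu\neq0$, then $\nu\in B+\cA$.} Division by $Q$ with respect to $Y_n$ takes at most $D$ steps and gives
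\begin{equation}\label{div}
Q_0^DP_\nu=P_\nu^\sharp\,Q+P_\nu^\flat,\qquad\deg_{Y_n}P_\nu^\flat<e.
\end{equation}
The polynomials $P_\nu^\sharp$ and $P_\nu^\flat$ have total degree at most $(\delta+1)D$. Their coefficients are linear forms in the $p_{b,I}$. For $\nu\leq X$, the coefficients of these forms make up a family of size $O(t)+\ell^{O(1)}=o(s)$.

We impose the conditions
\begin{equation}\label{vanish}
P_\nu^\flat=0\qquad\mbox{for all }\nu\leq ET.
\end{equation}
By proposition \ref{PB}(3), they amount to at most
\[[\LL:\QQ]\,36^dE\,\#B\cdot e\,\big((\delta+1)D+1\big)^{n-1}\]
equations over $\ZZ$. By (\ref{count}), there are at least twice as many unknowns. Also $\#B\leq T+1$, by proposition \ref{PB}(2). Siegel's lemma gives a solution $P\neq0$ with $\log\mathrm{length}(P)=o(s)$. For this $P$ and all $\nu\leq X$, the polynomials $P_\nu^\sharp$ and $P_\nu^\flat$ have size at most $s$.

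\begin{Lemma}\label{first}
There is a least $\nu_0$ with $P_{\nu_0}^\flat\neq0$. It satisfies $\nu_0>ET$ and $\nu_0=o(X)$.
\end{Lemma}
\Proof Since $e\geq1$, there is $\xi^*\in\CC^n$ with $Q(\xi^*)=0$ and $Q_0(\xi^*)\neq0$. Write $R_i=A_i/(1-A_i')$ as in section \ref{half}, and put
\[\Pi=\prod_{i\leq n}\ \prod_{\gamma\leq N}\sigma_\gamma(1-A_i').\]
Then $\ord\Pi=0$, and $\Pi$ and the $\Pi\varphi_i$ are finite sums with non-negative exponents $O(N\ell^r)$. Hence $\Pi^DP(U,\xi^*+\varphi-Y)$ is a non-zero polynomial of degree at most $D$ in $Y$, with exponents in $[0,2T]$. We substitute $f_i$ for $Y_i$ and apply property Z. This gives
\[\ord\sum_\nu P_\nu(\xi^*)U^\nu\leq2T(\log2T)^c=o(X).\]
By (\ref{div}), $P_\nu(\xi^*)\neq0$ implies $P_\nu^\flat\neq0$. The lower bound for $\nu_0$ is (\ref{vanish}).

\subsection{The value of the auxiliary function.}

By (\ref{major}), the series $y_i$ converge absolutely at $u$, and $\varphi_i(u)=\xi_i-y_i(u)$. So the algebraic number
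\[\Xi=P(u,\varphi_1(u),\ldots,\varphi_n(u))\in\LL\]
is equal to $\sum_\nu P_\nu(\xi)u^\nu$. Using (\ref{div}), we write
\[Q_0(\xi)^D\,\Xi=P_{\nu_0}^\flat(\xi)u^{\nu_0}+\Sigma_1+\Sigma_2+\Sigma_3,\]
where
\[\Sigma_1=\sum_{\nu_0<\nu\leq X}P_\nu^\flat(\xi)u^\nu,\qquad
\Sigma_2=Q(\xi)\sum_{\nu\leq X}P_\nu^\sharp(\xi)u^\nu,\]
\[\Sigma_3=Q_0(\xi)^D\sum_{\nu>X}P_\nu(\xi)u^\nu.\]
On $B+\cA$ we have $\log|u^\nu|=-\lambda\nu+O(1)$, by (\ref{lam}) and proposition \ref{PB}(1).

The induction hypothesis $(\mathrm S_{n,e-1})$ applies to $Q_0$ and to $P_{\nu_0}^\flat$, with $s$ in place of $t$. With (\ref{scales}) and the trivial upper bounds, it gives
\[\log|Q_0(\xi)|=o(G),\qquad\log|P_{\nu_0}^\flat(\xi)u^{\nu_0}|=-\lambda\nu_0+o(G).\]
By proposition \ref{PB}(2), every exponent occurring in $\Sigma_1$ is at least $\nu_0+G$, and $\Sigma_1$ and $\Sigma_2$ have at most $X+1$ terms each. Using (\ref{small}) for the second sum, we get
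\[|\Sigma_1|\leq e^{-\lambda\nu_0-\lambda G+o(G)},\qquad|\Sigma_2|\leq e^{-X+o(G)}.\]
Finally, (\ref{major}) gives $\sum_\nu|P_\nu(\xi)u^\nu|e^{\lambda\nu/2}\ll\mathrm{length}(P)$. Therefore
\[|\Sigma_3|\leq e^{-\lambda X/2+o(G)}.\]
Since $\nu_0=o(X)$, the term of exponent $\nu_0$ dominates all three sums. We conclude that $\Xi\neq0$ and that
\[\log|\Xi|=-\lambda\nu_0+o(G)\leq-\lambda ET+o(T).\]
On the other hand, $\hgt(\Xi)\leq c_1T+o(T)$, by (\ref{head}) and the definition of $c_1$. As $\lambda E>[\LL:\QQ]c_1$, this contradicts Liouville's inequality. Thus $(\mathrm S_{n,e})$ holds, and proposition \ref{PC} is proved.

\subsection{Conclusion.}

Propositions \ref{PZ} and \ref{PC} give the ``if'' part of theorem \ref{T1}. For its last assertion, choose a maximal subfamily of the $f_i$ which is linearly independent modulo $\Qb(U)$. Its values are algebraically independent. By section \ref{half}, relations of the stated form express each of the other values in terms of these. Such relations therefore generate the ideal.

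The same two propositions give theorem \ref{T2}(i). They also give theorem \ref{T2}(ii) when the ratios of consecutive elements of $\{\gamma:a_\gamma\neq0\}$ are bounded. Otherwise, take consecutive elements $\gamma'<\gamma''$ with $\gamma''/\gamma'\to\infty$, and put
\[\Xi=\sum_{\gamma\geq\gamma''}a_\gamma u^{\gamma\mu}.\]
For $a_\gamma\neq0$ we have $\log|a_\gamma u^{\gamma\mu}|=-\lambda(u)\mu\gamma+O(\log\gamma)$. By (\ref{baker}), the first term dominates, so $0<|\Xi|\leq e^{-\lambda(u)\mu\gamma''/2}$. If the whole sum were algebraic, $\Xi$ would lie in a fixed number field and have height $O(\gamma')$. This contradicts Liouville's inequality, and both theorems are proved.

\section{Appendix.}

\subsection{Proof of the corollaries \ref{C1} and \ref{C2}.}

\noindent{\bf Proof of corollary \ref{C1}.} Choose $k\geq1$ such that every $\eta_j^k$ fixes every $\zeta_i$. The $\eta_j^k$ generate an admissible semigroup, to which we apply theorem \ref{T1}. Put
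\[f_i=\sum_{\nu\in M\cap\Gamma\Delta}\zeta_i^\nu U^{\beta_i\nu},\qquad
R_i=\sum_{0\leq n_j<k}R_\Delta\big(\eta_1^{n_1}\cdots\eta_{d-1}^{n_{d-1}}.(\zeta_i(\beta_i.U))\big).\]
Then $\prod_j(1-\sigma_{\eta_j^k})f_i=R_i$, the point $v$ is regular for $R_i$, and $f_i(v)=f_\Delta(u_i)$. The first part follows.

For the second part we must show that $\rho=\sum c_if_i$ is not rational unless all the $c_i$ vanish. We use the idea of the irrationality criterion of \cite[Section 2]{Pe}. Suppose that the $c_i$ are not all zero. The function
\[\Psi(\nu)=\sum_{i:\ \nu\in\beta_iM}c_i\,\zeta_i^{\nu/\beta_i}\qquad(\nu\in M)\]
is periodic modulo a subgroup of finite index, and by hypothesis it is not identically zero. So $\Psi(\nu)\neq0$ for some $\nu\in M\cap\cO$. Put $\eta=(\eta_1\cdots\eta_{d-1})^k$. For large $n$, all the numbers $\eta^n\nu/\beta_i$ lie in $\Gamma\Delta$. The coefficient of $U^{\eta^n\nu}$ in $\rho$ is then $\Psi(\nu)$.

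All the exponents of $\rho$ lie in $\cO$. Say that their second conjugates are positive; the other case is symmetric. Let $A$ be a non-zero finite sum, and let $b$ be its exponent with the least second conjugate. We have $(\eta^n\nu)^{(2)}\to0$. So for large $n$, and for every other exponent $b'$ of $A$, the number $b+\eta^n\nu-b'$ lies outside $\cO$. Hence $b+\eta^n\nu$ is an exponent of $A\rho$ for all large $n$. Thus $A\rho$ is never a finite sum, and $\rho$ is not rational.

\medskip

\noindent{\bf Proof of corollary \ref{C2}.} Put
\[F_{l,n}=\Big(z\frac{\mathrm d}{\mathrm dz}\Big)^l\big(F(z^n)\big),\qquad\mbox{so that}\qquad(1-p^l\sigma_p)(1-q^l\sigma_q)F_{l,n}=n^lz^n.\]
For fixed $n$, the numbers $F_{l,n}(\alpha)$ and $F^{(l)}(\alpha^n)$ are related by an invertible triangular matrix with algebraic entries. By theorem \ref{T1}, it suffices to show that the $F_{l,n}$ with $pq\nmid n$ are linearly independent modulo $\Qb(z)$.

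The exponents of a linear combination of these series have density zero. If the combination is rational, it is therefore a polynomial. Its coefficient of $z^k$ is $\sum_{n:\,k\in n\Gamma}P_n(k)$ for finitely many polynomials $P_n$, and we must show that they all vanish.

Every positive integer is uniquely of the form $n_0p^aq^b$ with $p\nmid n_0$ and $q\nmid n_0$, and the condition $pq\nmid n$ means $ab=0$. Fix $n_0$ and $a$, and let $b\to\infty$ in $k=n_0p^aq^b$. We obtain the polynomial identity
\[\sum_{b'\geq0}P_{n_0q^{b'}}+\sum_{1\leq a'\leq a}P_{n_0p^{a'}}=0\qquad(a\geq0).\]
Hence $P_{n_0p^a}=0$ for $a\geq1$. By symmetry $P_{n_0q^b}=0$ for $b\geq1$, and then $P_{n_0}=0$.

\subsection{Other problems.}\label{other}

The proof gives some quantitative information: $(\mathrm S_{m,e})$ is a weak measure of algebraic independence in each fixed degree. It does not settle the three questions below.

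\medskip

\noindent{\bf Problem (1).} Extend the corollaries to several multiplicatively independent points. For instance, are $F(1/2)$ and $F(1/3)$ algebraically independent? Our argument needs a set $B$ with at most $T/G+1$ elements, and the product of the sets attached to the different points is in general too large.

\medskip

\noindent{\bf Problem (2).} For $d\geq3$, treat the sum of $U^\nu$ over all totally positive $\nu\in M$, or over the points of $M$ in a polyhedral cone bounded by hyperplanes $\nu^{(i)}=0$. These sums give another possible reading of Pellarin's problem. They involve units with several large conjugates, and they are not covered here.

\medskip

\noindent{\bf Problem (3).} Treat three pairwise coprime generators, as in $\sum z^{2^a3^b5^c}$. Section 2 applies without change. What is missing is proposition \ref{PB}, and we do not expect it to hold in that case.

\end{document}
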